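# The injective norm of random tensors, uniformly in the order and the dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the injective norm, with its exact leading constant, of a real or complex random tensor with independent sub-Gaussian entries. The estimate is two-sided and nonasymptotic. Its relative error tends to zero whenever the number of entries grows, with no relation assumed between the order and the dimensions. For fixed local dimension and growing order we remove the sub-Gaussian assumption: we give a necessary and sufficient tail condition for the upper bound of Dartois and McKenna to hold, and show that the bound is then an equality.

*Keywords and phrases:* Injective norm, Random tensors, Universality, Geometric entanglement, Spherical spin glass

## 1. Introduction

Dartois and McKenna [DM26, Theorem 3.1] used a moment method to bound from above the expected injective norm of a tensor with i.i.d. entries. They assume that the entries are symmetric and have moments no larger than the Gaussian ones. They consider two regimes: fixed dimension with growing order, and fixed order with proportionally growing dimensions. The purpose of this paper is to replace these bounds by one asymptotically exact formula, which covers all regimes and a much larger class of entries.

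### 1.1. Problem set-up and models

Let $\mathbb K\in\{\mathbb R,\mathbb C\}$, $p\ge3$ and $d_1,\dots,d_p\ge2$. We call $(d_1,\dots,d_p)$ the *format* and put $D=d_1\cdots d_p$. Let $\mathcal M$ be the set of products $x_1\otimes\dots\otimes x_p$ of unit vectors $x_i\in\mathbb K^{d_i}$. The injective norm of $T\in\bigotimes_i\mathbb K^{d_i}$ is
$$\|T\|=\max_{x\in\mathcal M}\operatorname{Re}\langle T,x\rangle,\qquad \langle T,x\rangle=\sum_I\overline{T_I}\,x_I .$$

**Definition 1.1.** A $\mathbb K$-valued random variable $\xi$ is *standardized* if $\mathbb E\xi=0$, $\mathbb E|\xi|^2=1$ and, when $\mathbb K=\mathbb C$, also $\mathbb E\xi^2=0$. It is *$K$-sub-Gaussian* if $\mathbb Ee^{|\xi|^2/K^2}\le2$.

Throughout, $T$ has independent standardized entries, and $G$ is the Gaussian tensor of this kind. Model $A_{\mathbb K}$ of [DM26] is $D^{-1/(2p)}T$ with i.i.d. *rigidly sub-Gaussian* entries. These are symmetric (circularly so over $\mathbb C$), and their even absolute moments are at most the Gaussian ones. In particular they are standardized and $2$-sub-Gaussian.

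### 1.2. Results

Define $\Lambda,\Delta>0$ by
$$\Lambda^2=\inf_{t_1,\dots,t_p>0}\Big(1+\sum_{i=1}^p\frac1{t_i}\Big)\sum_{i=1}^p(d_i-1)\log(1+t_i),\qquad \Delta^2=p\log\frac{2\Lambda^2}{p}.\tag{1.1}$$
As $D\to\infty$, one always has $\Lambda\to\infty$ and $\Delta/\Lambda\to0$. If all $d_i$ equal $d$, then
$$\Lambda=\sqrt{p(d-1)}\,E_0(p),\qquad E_0(p)^2=\inf_{t>0}(1+p/t)\log(1+t)\sim\log p .$$

**Theorem 1.2 (Informal main theorems).** *For sub-Gaussian entries and every format,*
$$\|T\|=\Lambda+O\big(\Delta+\Lambda^{3/4}\log\Lambda\big)\quad\text{in }L^1,$$
*with a constant that does not depend on the format (Theorem 4.1). For Gaussian entries the error is $O(\Delta)$ (Theorem 3.1).*

*For fixed $d$ and i.i.d. entries with any standardized law $\xi$, one has $\mathbb E\|T\|\sim\sqrt{(d-1)p\log p}$ as $p\to\infty$ if and only if*
$$\liminf_{t\to\infty}\frac{\log t}{t^2}\,\log\frac1{\mathbb P(|\xi|>t)}\ \ge\ \frac{\log d}{2(d-1)}$$
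*(Theorem 5.1).*

Thus the large-order bound of [DM26] is exact, and we show that its second-order term is exact too. For $p\ge3$ their fixed-order bound is always strictly larger than the true limit (Appendix A).

We expect that the term $\Lambda^{3/4}\log\Lambda$ can be removed, but we do not prove this. The symmetric and bounded-rank models of [DM26] are not treated here.

### 1.3. Context

**Spin glasses.** The constant $E_0(p)$ is the ground state energy of the spherical $p$-spin model [ABC13]. For Gaussian tensors with equal dimensions, [DM24] proved upper bounds by the Kac–Rice formula. Bates and Sohn [BS25] proved the matching lower bound for real tensors of fixed order. Stojnic [Sto25] reached the same value by comparing exponential moments, and the real case of Lemma 3.2 uses this comparison.

For real Gaussian tensors of fixed order and proportional dimensions, the limit follows from Subag's formula [Sub23], which Chen and Mourrat [CM26] made unconditional. These limit theorems are not uniform in the format, so we prove our own Gaussian estimate. Its lower bound borrows an idea of Huang and Sellke [HS23]: condition on a critical point, and show by interpolation that it is the global maximum.

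**Universality.** For real models of fixed order, Sawhney and Sellke [SS24] proved universality of the ground state under a $2p$-th moment condition. We adapt their method, which enumerates localized coordinates and treats linear terms by rotation invariance. Lin and Lu [LL26] proved bounds in terms of fiber norms for all formats, with unspecified universal constants. They also showed that Rademacher tensors with $d=2$ have norm of order $\sqrt{p\log p}$. We know of no earlier result giving the exact constant for non-Gaussian entries and growing order.

**Quantum information.** The geometric entanglement of a unit tensor $\psi$ is $-2\log\|\psi\|$. For Haar random states of many qubits it was estimated in [GFE09, AS17]. For the Steinhaus random states of [DM26], Theorem 4.1 shows that it equals $\log(D/\Lambda^2)+o(1)$ in probability as $D\to\infty$.

### Organization of the paper

Section 2 studies the variational problem (1.1), and Section 3 treats Gaussian tensors. Sections 4 and 5 apply the Gaussian result to sub-Gaussian tensors and to fixed local dimension. Appendix A compares our formula with the moment bound.

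### Notations

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, $\|x\|_\infty$ for the largest modulus of a coordinate, and $\|T\|_{\mathbb C}$ for the injective norm over $\mathbb C$. The letter $C$ denotes universal constants, and $C_K$ constants depending only on $K$. Only finitely many formats have $\Lambda$ below a given bound, and $\mathbb E\|T\|\le\sqrt D$. We may therefore assume in all proofs that $\Lambda$ is large.

## 2. Deterministic estimates

Put $n_i=d_i-1$ and $N=\sum_in_i$. The arguments of this section also apply when all $n_i$ are doubled. For $r\in[0,1)^p$ set
$$\rho=\prod_jr_j,\quad s_i=\prod_{j\ne i}r_j,\quad \ell_i=(1-r_i^2)s_i^2,\quad b_i=(1-r_i^2)(1-s_i^2),\quad v=1-\rho^2-\sum_i\ell_i,$$
and, for $c>0$,
$$\Phi_r(c)=\frac{vc^2}2+\frac12\sum_i\min_{t>0}\Big(\frac{b_ic^2}t+n_i\log(1+t)\Big).$$
At $r=0$ we have $v=b_i=1$, and we write $\Phi=\Phi_0$. Optimizing first over $c$ shows that $\Lambda=\inf_c\Phi(c)/c$. In particular, the $t_i$ in (1.1) may be taken equal when the dimensions are equal.

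We will use the elementary bounds
$$\max(N,\,p\log p)\le\Lambda^2,\qquad \Lambda\le\sum_i\sqrt{n_i},\qquad \max(p\log 2,\,\log D,\,\log\Lambda)\le\Delta^2.\tag{2.1}$$
The first follows from $(1+1/t)\log(1+t)\ge1$ and $(1+p/t)\log(1+t)\ge\log(1+p)$. For the second, take $t_i=s/\sqrt{n_i}$ and let $s\to0$. The third uses $D\le(1+N/p)^p$ and $p\le N\le\Lambda^2$.

The next inequality will control the landscape at all distances from a given critical point.

**Proposition 2.1.** *For $r\in[0,1)^p$ and $\delta\ge0$, we have $v\le4(1-\rho)^2$ and*
$$\inf_{c>0}\frac{\Phi_r(c)+\delta^2}{c}\le(1-\rho)(\Lambda+3\delta).$$

*Proof.* Consider $p$ independent trials with success probabilities $1-r_i^2$. Then $v$ is the probability of at least two successes, so $v\le(1-\rho^2)^2\le4(1-\rho)^2$. Also $b_i$ is the probability that trial $i$ and some other trial succeed. Since $p\ge3$, it follows that $0<v<\frac12\sum_i b_i$.

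Define
$$f(w)=\inf_{t>0}\Big(w+\frac1t\Big)\log(1+t),\qquad \omega(t)=\frac{(1+t)\log(1+t)-t}{t^2}=\int_0^1\frac{1-s}{1+st}\,ds .$$
The function $\omega$ decreases from $1/2$ to $0$. The $t$-derivative of the expression defining $f$ is $(w-\omega(t))/(1+t)$. So for $0<w<1/2$ the infimum is attained where $\omega(t)=w$, and $f'(w)/f(w)=1/(w+1/t)$.

This last quantity is at most $(1-2w)/(w(1-w))$ exactly when $(1+tw)^2\le1+t$. That condition is the classical inequality $\log(1+t)\le t/\sqrt{1+t}$. Hence
$$w\mapsto\frac{f(w)}{w(1-w)}\quad\text{is nonincreasing on }(0,1/2).\tag{2.2}$$

The minimizers $t_i$ in $\Phi_r(c)$ solve $t_i^2/(1+t_i)=b_ic^2/n_i$. With $y_i=\omega(t_i)$, this gives
$$n_i\log(1+t_i)=c^2b_i(y_i+1/t_i).\tag{2.3}$$
Choose $c$ so that $\sum_i b_iy_i=v$. By (2.3),
$$\Phi_r(c)/c=\sum_i\sqrt{n_ib_if(y_i)}.$$
The positive numbers $w_i=(b_iy_i+\ell_i)/(1-\rho^2)$ sum to one. Cauchy–Schwarz in (1.1) therefore gives $\Lambda\ge\sum_i\sqrt{n_if(w_i)}$.

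For $\delta=0$ it now suffices to show that $b_if(y_i)\le(1-\rho)^2f(w_i)$. We drop the index, so that $\rho=rs$. If $w\ge y$, use $b\le(1-rs)^2$ and the monotonicity of $f$. If $w<y$, use (2.2) together with
$$w(1-w)=\frac{b\,[y+s^2(1-y)]\,[1-y+r^2y]}{(1-\rho^2)^2}\ge\frac{b\,y(1-y)(1+\rho)^2}{(1-\rho^2)^2}=\frac{b\,y(1-y)}{(1-\rho)^2}.$$

Finally, scaling $t$ in proportion to $c$ shows that $\Phi_r(c)/c-vc/2$ is nonincreasing. For general $\delta$, replace the chosen $c$ by $c+\delta\sqrt{2/v}$. This adds at most $\delta\sqrt{2v}\le3\delta(1-\rho)$ to the bound. ∎

We also need the Legendre transform of $\Phi$. We have
$$\Phi'(c)=c+\sum_i\mu_i(c),\qquad \mu_i(c)=\tfrac12\big(\sqrt{c^2+4n_i}-c\big),$$
so $\Phi'$ is strictly convex and $\Phi''\le1$. By (2.3), $c\Phi'-\Phi=\frac{c^2}2(1-\sum_iy_i)$. Thus $\Phi(c)/c$ attains its minimum at some $c_*>0$, where $\Phi'(c_*)=\Lambda$ and $\Phi''(c_*)\ge0$.

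For $\lambda\ge\Lambda$ put $\Psi(\lambda)=\sup_{c\ge c_*}(c\lambda-\Phi(c))$. Then $\Psi(\Lambda)=0$, and $\Psi'$ is the inverse of $\Phi'$ on $[c_*,\infty)$. So $\Psi'$ is positive and concave, $\Psi''\ge1$, and
$$\Psi(\Lambda+s)\ge\tfrac12s^2\Psi''(\Lambda+s)\ge\tfrac12s^2\qquad(s>0).\tag{2.4}$$
Moreover, $\min_t(c^2/t+n\log(1+t))=n\log(ec^2/n)+O(n^2/c^2)$ and $0\le\Phi'(c)-c\le N/c$. Hence
$$\Psi(\lambda)=\frac{\lambda^2}2-N\log\lambda-\sum_i\frac{n_i}2\log\frac e{n_i}+O(1)\qquad\text{at }\lambda=\Lambda^3.\tag{2.5}$$

## 3. Gaussian tensors

**Theorem 3.1.** *For both fields and every format, $\mathbb E\big|\|G\|-\Lambda\big|\le C\Delta$.*

Let $\nu=\dim_{\mathbb R}\mathbb K$. In this section only, we multiply $G$ by $\sqrt\nu$ and put $n_i=\nu(d_i-1)$. Then $G$ is a standard Gaussian vector for $\operatorname{Re}\langle\cdot,\cdot\rangle$, the number $\Lambda$ is multiplied by $\sqrt\nu$, and $\Delta$ changes by a bounded factor. Set $\varepsilon=p/(2\Lambda^2)\le1/2$, so that $\Delta^2=p\log(1/\varepsilon)$ and $\varepsilon\Lambda\le\Delta$.

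### 3.1. Proof of Theorem 3.1: Upper bound

**Lemma 3.2.** *Let $r\in[0,1)^p$. Let $X$ be a continuous centered Gaussian process on a compact set of tuples $y=(y_1,\dots,y_p)$ of unit vectors. Assume that each $y_i$ is confined to a real subspace of $\mathbb K^{d_i}$ of dimension at most $n_i+1$, and that*
$$\mathbb EX(y)X(y')=\operatorname{Re}\Big(\prod_iR_i-\rho^2-\sum_i\ell_iS_i\Big),\qquad S_i=\langle y_i,y_i'\rangle,\quad R_i=r_i^2+(1-r_i^2)S_i.\tag{3.1}$$
*Then, for all $c>0$,*
$$\log\mathbb Ee^{c\sup X}\le\Phi_r(\sqrt{1+\varepsilon}\,c)+C\Delta^2,\qquad \mathbb E\sup X\le(1-\rho)(\Lambda+C\Delta).$$

*Proof.* The second bound follows from the first by Jensen's inequality and Proposition 2.1. For the first we may assume that the index set is finite.

Let $Y(y)=\sum_i\sqrt{b_i}\operatorname{Re}\langle g_i,y_i\rangle$, with standard Gaussian vectors $g_i$ independent of each other and of $X$. Put $B=\sum_ib_i$. For $u\in[0,1]$ and $\beta\ge2c$ set
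$$a=1+\varepsilon-u,\quad H=\sqrt u\,X+\sqrt a\,Y,\quad Z=\sum_ye^{\beta H(y)},\quad m=c/\beta,\quad \varphi(u)=\log\mathbb EZ^m .$$
Let $[\,\cdot\,]$ denote the average over independent samples $y^1,y^2,\dots$ from $e^{\beta H}/Z$, followed by the expectation tilted by $Z^m$.

Suppose that $\chi$ is centered and jointly Gaussian with $H$, and write $K_{jl}$ for the kernel $\mathbb E\chi(y)H(y')$ evaluated at $(y^j,y^l)$. For a deterministic function $F$ of $k$ samples, Gaussian integration by parts gives
$$[\chi(y^1)F]=\beta\Big[F\Big(\sum_{j\le k}K_{1j}-(k-m)K_{1,k+1}\Big)\Big].\tag{3.2}$$
Taking $\chi=\partial_uH$ and $F=1$, we obtain
$$\varphi'(u)=\frac{c^2}2(v-B)-\frac{c\beta(1-m)}2[\mathcal D],\qquad \mathcal D=\operatorname{Re}\Big(\prod_iR_i-1+\sum_i(1-R_i)\Big).\tag{3.3}$$

*Real case.* For $x_i\in[-1,1]$, induction gives $\prod_ix_i\ge1-\sum_i(1-x_i)$. Hence $\mathcal D\ge0$.

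*Complex case.* Here $\mathcal D$ can be negative. Relabel so that $r_1=\min_ir_i$, write $R_i=x_i+\mathrm i\theta_i$, and put
$$\Theta^2=\Big(\sum_{i\ge2}\theta_i\Big)^2+\sum_{i\ge2}\theta_i^2 .$$
We claim that
$$\mathcal D\ge-C(\Theta^2+|\theta_1|\Theta).\tag{3.4}$$
This is clear if $\sum_i(1-x_i)\ge2$, if $\Theta\ge1/2$, or if $\Theta=0$. Otherwise $|\sum_{i\ge2}x_i\theta_i|\le3\Theta$. Since
$$|x_i+\zeta\theta_i|^2\le\exp(2x_i\theta_i\operatorname{Re}\zeta+|\zeta|^2\theta_i^2),$$
the real polynomial $Q(\zeta)=\prod_{i\ge2}(x_i+\zeta\theta_i)$ is bounded by $e^4$ on $|\zeta|\le1/\Theta$. Its $k$-th coefficient therefore has modulus at most $e^4\Theta^k$. It follows that $|\operatorname{Im}Q(\mathrm i)|\le C\Theta$ and $|\operatorname{Re}Q(\mathrm i)-Q(0)|\le C\Theta^2$. As $\prod_iR_i=R_1Q(\mathrm i)$, the real case now gives (3.4).

Next we show that the imaginary parts are small on average. For real $\alpha_i$ let
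$$\chi(y)=\sum_i\alpha_ib_i^{-1/2}\operatorname{Re}\langle g_i,\mathrm iy_i\rangle,\qquad q_{jl}=\sum_i\alpha_i\operatorname{Im}\langle y_i^j,y_i^l\rangle .$$
Then $K_{jl}=\sqrt a\,q_{jl}$ is antisymmetric. Integrating by parts twice,
$$0\le[\chi(y^1)^2]=\sum_i\frac{\alpha_i^2}{b_i}-a\beta^2(1-m)\big[q_{12}^2-(2-m)q_{12}q_{13}\big].$$
Expanding $[(q_{12}+q_{23}+q_{31})^2]\ge0$ gives $[q_{12}q_{13}]\le\frac12[q_{12}^2]$. So, with $\gamma=ac\beta(1-m)/2$,
$$\gamma[q_{12}^2]\le\sum_i\alpha_i^2/b_i .$$
Apply this with $\alpha_i\in\{0,1-r_i^2\}$. For $i\ge2$ we have $s_i\le r_1\le r_i$ and $s_1\le r_i$. Hence
$$\gamma[\theta_1^2]\le\frac{1-r_1^2}{1-s_1^2},\qquad \gamma[\Theta^2]\le2\sum_{i\ge2}\frac{1-r_i^2}{1-r_1^2}\le2p\min\Big(1,\frac{1-s_1^2}{1-r_1^2}\Big).$$
By (3.4) and Cauchy–Schwarz, $-\gamma[\mathcal D]\le Cp$.

*Conclusion.* In both cases (3.3) gives $\varphi'\le\frac{c^2}2(v-B)+Cp/a$. Integrating and letting $\beta\to\infty$,
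$$\log\mathbb Ee^{c\max(X+\sqrt\varepsilon Y)}\le\log\mathbb Ee^{c\sqrt{1+\varepsilon}\max Y}+\tfrac{c^2}2(v-B)+C\Delta^2.\tag{3.5}$$
Evaluating at a maximizer of $X$ shows that the left side is at least $\log\mathbb Ee^{c\max X}+\varepsilon Bc^2/2$.

For a standard Gaussian $g\in\mathbb R^{n+1}$ and $h,t>0$,
$$\mathbb Ee^{h|g|}\le\frac{|\mathbb S^n|}{(2\pi)^{n/2}}\max_{x>0}x^ne^{hx-x^2/2}\le Ce^{h^2/2+h^2/(2t)}(1+t)^{n/2}.$$
The first step uses strong log-concavity of the radial integrand. The second uses $2hx\le h^2(1+t)/t+tx^2/(1+t)$ and Stirling's formula. Apply this bound to each summand of $Y$ in (3.5). The terms proportional to $B$ cancel, and the lemma follows. ∎

Now take $r=0$ and restrict each $y_i$ to have a real first coordinate. For every $\zeta\in\mathbb K$ with $|\zeta|=1$, the process $\operatorname{Re}(\zeta\langle G,\otimes_iy_i\rangle)$ satisfies Lemma 3.2. A set of $C/\varepsilon$ phases $\zeta$ captures $\|G\|$ up to a factor $\sqrt{1+\varepsilon}$. Therefore $\log\mathbb Ee^{c\|G\|}\le\Phi((1+\varepsilon)c)+C\Delta^2$. By Proposition 2.1 and Markov's inequality,
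$$\mathbb E\|G\|\le\Lambda+C\Delta,\qquad \mathbb P\big(\|G\|>(1+\varepsilon)\lambda\big)\le e^{-\Psi(\lambda)+C\Delta^2}\quad(\lambda\ge\Lambda).\tag{3.6}$$

### 3.2. Proof of Theorem 3.1: Lower bound

Let $x^0=e_1\otimes\dots\otimes e_1$ and $\rho(x)=|\langle x^0,x\rangle|$. Form $W$ from $G$ by keeping the entries with at least two indices different from $1$, and setting the others to zero. Define
$$M=\sup_{x\in\mathcal M,\ \rho(x)<1}\frac{|\langle W,x\rangle|}{1-\rho(x)}.$$
If $\lambda>M$, then $x^0$ is the unique maximizer of $\operatorname{Re}\langle\lambda x^0+W,\cdot\rangle$ on $\mathcal M$.

**Lemma 3.3.** *There is a universal $C_0\ge2$ such that $\mathbb P(M>\Lambda+C_0\Delta)\le\Lambda^{-100}$.*

*Proof.* By Jensen's inequality and (3.6), $\mathbb E\|W\|\le\Lambda+C\Delta$. Also $\mathbb E\|W\|_{\mathbb C}\le C\Lambda$, since a real $W$ is the real part of a complex one. By Gaussian concentration and $\Delta^2\ge\log\Lambda$, bounds of the same form hold for the norms themselves outside probability $\Lambda^{-101}$. This handles the points with $\rho(x)\le\varepsilon$.

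Up to a phase, any other point has the form
$$x=H^{-1/2}\bigotimes_i(e_1+\tau\sigma_iy_i),\qquad H=\prod_i(1+\tau^2\sigma_i^2)<\varepsilon^{-2}.$$
Here $y_i\perp e_1$ are unit vectors, $\sigma\in\mathbb R_+^p$ is a unit vector, and $0<\tau\le1/\varepsilon$. Let $\mathcal P$ be the set of such pairs $(\tau,\sigma)$. With $P=\langle W,\bigotimes_i(e_1+\tau\sigma_iy_i)\rangle$,
$$\frac{\langle W,x\rangle}{1-\rho(x)}=(1+\sqrt H)\,\frac{P/\tau^2}{(H-1)/\tau^2}.\tag{3.7}$$
For fixed $y$, both $P/\tau^2$ and $(H-1)/\tau^2$ are polynomials in $(\tau,\sigma)$. The second is at least $1$ on $\mathcal P$.

The inequality $1+(a+b)^2\le(1+a^2)^2(1+b^2)^2$ shows that $\prod_i(1+|\tau\sigma_i|^2)\le C\varepsilon^{-4}$ on the complex $\varepsilon$-neighborhood of $\mathcal P$. There the two polynomials are bounded by $C\varepsilon^{-2}\|W\|_{\mathbb C}$ and $C\varepsilon^{-4}$ respectively; for $|\tau|\le1$ use the maximum principle in $\tau$. By Cauchy's estimates, the values of (3.7) at two points of $\mathcal P$ at distance $\delta\le\varepsilon/2$ differ by at most $\varepsilon^{-C}\delta\|W\|_{\mathbb C}$.

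At a cost of $C\varepsilon\Lambda\le C\Delta$, we may therefore restrict $(\tau,\sigma)$ and the phase $\zeta$ to a net of size $\varepsilon^{-Cp}=e^{C\Delta^2}$. We choose the net so that all $\sigma_i>0$.

At a net point, the process $y\mapsto\operatorname{Re}(\zeta\langle W,x\rangle)$ has covariance (3.1) with $r_i=(1+\tau^2\sigma_i^2)^{-1/2}$. After division by $1-\rho$, its variance is at most $4$ by Proposition 2.1, and its expected supremum is at most $\Lambda+C\Delta$ by Lemma 3.2. Gaussian concentration and a union bound finish the proof. ∎

Write $\lambda_j=\Lambda+jC_0\Delta$ and $\Omega=\{M\le\lambda_1\}$. View $z=(z_1,\dots,z_p)$, with $z_i\perp e_1$, as a vector in $\mathbb R^N$. Define a real symmetric matrix $A$ by
$$\operatorname{Re}\Big\langle W,\bigotimes_i(e_1+z_i)\Big\rangle=\tfrac12z\cdot Az+O(|z|^3).$$
Letting $x\to x^0$ in the definition of $M$ shows that $\|A\|_{\rm op}\le M$.

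**Lemma 3.4.** *For $\lambda_2\le\lambda\le\Lambda^3$,*
$$\mathcal L(\lambda):=-\frac{\lambda^2}2+\sum_i\frac{n_i}2\log\frac e{n_i}+\mathbb E[\log\det(\lambda-A)\mid\Omega]\ \ge\ -\Psi(\lambda)-C\Psi(\lambda_1).$$

*Proof.* Let $\Pi_i$ project onto the $i$-th block of $\mathbb R^N$, and put $X^\circ=X-\sum_i\Pi_iX\Pi_i$. Let $J$ be multiplication by $\mathrm i$ in the complex case, and let $J=0$ in the real case. For symmetric matrices $X,Y$, the covariances of the entries of $A$ give
$$\mathbb E\,AXA=\sum_i\Pi_i\operatorname{tr}((1-\Pi_i)X)+(X-JXJ)^\circ,$$
$$\mathbb E\operatorname{tr}(AX)\operatorname{tr}(AY)=2\operatorname{tr}\big(X(Y+JYJ)^\circ\big).$$

For nonreal $\zeta$ put $R=(\zeta-A)^{-1}$, $U_i=\operatorname{tr}\Pi_iR$ and $U=\operatorname{tr}R$. Integration by parts in $\zeta R=1+AR$, followed by the Gaussian covariance formula, yields
$$\begin{aligned}\zeta\,\mathbb EU_i={}&n_i+\mathbb EU_i\,\mathbb E(U-U_i)+\mathbb E\operatorname{tr}\big(\Pi_i(R-JRJ)^\circ R\big)\\&+2\int_0^1\mathbb E\operatorname{tr}\big(R\Pi_iR\,(Y_s+JY_sJ)^\circ\big)\,ds .\end{aligned}$$
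Here $Y_s=R_s(1-\Pi_i)R_s$, and $R_s$ is the resolvent built from a copy of $W$ having correlation $s$ with $W$.

Take $\zeta=\lambda+\mathrm i\Lambda^{-12}$, so that all resolvents have norm at most $\Lambda^{12}$. By Lemma 3.3 we may restrict both copies to $\Omega$, and then replace $\zeta$ by $\lambda$, with total error $O(\Lambda^{-7})$.

On $\Omega$ we have $(2\lambda)^{-1}\le R\le(\lambda-\lambda_1)^{-1}\le1$. So the last two traces are bounded in modulus by $C|\Pi_iR|^2\le CU_i/(\lambda-\lambda_1)$. This bound also absorbs the $O(\Lambda^{-7})$ error. Writing $m_i=\mathbb E[U_i\mid\Omega]$ and $m=\sum_im_i$, we obtain
$$m_i(a+m_i)\le n_i,\qquad\text{where }a=\lambda-\delta-m,\quad\delta=\frac{C_1}{\lambda-\lambda_1},$$
with $C_1$ universal.

Whenever $a>0$, this gives $m_i\le\mu_i(a)$, and hence $\Phi'(a)\ge\lambda-\delta\ge\lambda_1>\Lambda$. In particular $a\ne c_*$. Now $a$ is continuous in $\lambda$, and $a>\Lambda>c_*$ at $\lambda=\Lambda^3$. Therefore $a>c_*$ on the whole interval, and
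$$-\mathcal L'(\lambda)=\lambda-m\ge a\ge\Psi'(\lambda-\delta)\ge\Psi'(\lambda)-\delta\,\Psi''(\lambda_1).$$
By (2.5), $\mathcal L(\Lambda^3)=-\Psi(\Lambda^3)+O(1)$. Integrating,
$$\mathcal L(\lambda)\ge-\Psi(\lambda)-C\Psi''(\lambda_1)\log\Lambda .$$
The lemma follows from (2.4) and $\log\Lambda\le\Delta^2$. ∎

We now bound the density of $\|G\|$ from below. The manifold $\mathcal M$ is homogeneous under changes of orthonormal basis in the factors. Its normal space at $x^0$ consists of the tensors $\lambda x^0+W$ with $\lambda\in\mathbb R$.

Consider the map $(x,w)\mapsto w$ on the normal bundle of $\mathcal M$. Its Jacobian is the absolute Hessian determinant of $\operatorname{Re}\langle w,\cdot\rangle$ at $x$. At $(x^0,\lambda x^0+W)$ with $\lambda>M$ this equals $\lambda^{\nu-1}\det(\lambda-A)$. The map is injective on the set where $x$ is the unique maximizer. By the area formula, the density of $\|G\|$ at almost every $\lambda>\lambda_1$ is at least
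$$\operatorname{vol}(\mathcal M)\,(2\pi)^{-(N+\nu)/2}e^{-\lambda^2/2}\,\mathbb E[\det(\lambda-A)\mathbf 1_\Omega].$$

The volume is $2^{1-p}\prod_i|\mathbb S^{d_i-1}|$ over $\mathbb R$, and $2\pi\prod_i\pi^{d_i-1}/(d_i-1)!$ over $\mathbb C$. In both cases it is at least $D^{-C}\prod_i(2\pi e/n_i)^{n_i/2}$. By Jensen's inequality and (2.1), the density is at least $e^{\mathcal L(\lambda)-C\Delta^2}$ on $[\lambda_2,\lambda_3]$. Put $\Psi_0=\Psi(\lambda_3)$, which is at least $\Delta^2$ by (2.4). Lemma 3.4 gives
$$\mathbb P(\|G\|>\lambda_1)\ge e^{-C_2\Psi_0}.$$
On the other hand, let $\lambda'=(1+\varepsilon)\lambda_{3L}$ with $L\ge1$. By (3.6) and the convexity of $\Psi$,
$$\mathbb P(\|G\|>\lambda')\le e^{-(L-C)\Psi_0}.$$

Let $q(\lambda)$ be the standard normal quantile of $\mathbb P(\|G\|\le\lambda)$. Ehrhard's inequality [Ehr83] states that the normal quantile of the Gaussian measure is concave under Minkowski combinations of convex sets. Thus $q$ is concave on $(0,\infty)$.

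For a large universal $L$, the two tail bounds give $q(\lambda')\ge2\sqrt{2C_2\Psi_0}\ge2q(\lambda_1)$. Hence $q(2\lambda_1-\lambda')\le0$, and the median of $\|G\|$ is at least $2\lambda_1-\lambda'\ge\Lambda-C\Delta$. Together with (3.6) and Gaussian concentration, this proves Theorem 3.1. ∎

## 4. Application: Sub-Gaussian tensors of arbitrary format

We return to the normalization of Section 1.

**Theorem 4.1.** *Let $T$ have independent, standardized, $K$-sub-Gaussian entries, not necessarily identically distributed. For both fields and every format,*
$$\mathbb E\big|\|T\|-\Lambda\big|\le C_K\big(\Delta+\Lambda^{3/4}\log\Lambda\big).$$
*In particular, $\|T\|/\Lambda\to1$ in $L^1$ along every sequence of formats with $D\to\infty$.*

**Remark 4.2.** In the normalization of [DM26], and for equal dimensions, the expected norm is
$$(1+o(1))\sqrt{\frac{p(d-1)}d}\,E_0(p)\qquad\text{as }p+d\to\infty\text{ in any manner.}$$

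We use a version of Lindeberg's replacement method for smoothed maxima [Cha05], in which a small dilation absorbs the error. Write $\mathbb E_cX=c^{-1}\log\mathbb Ee^{cX}$ for $c>0$, and $\mathbb E_0=\mathbb E$.

**Lemma 4.3.** *Let $(\xi_I)_{I\in\mathcal I}$ and $(\xi'_I)_{I\in\mathcal I}$ be families of independent standardized variables, each satisfying $\mathbb Ee^{|\xi|/K}\le2$. Let $\mathcal S$ be a finite set of tensors with $|x_I|\le\alpha$ for $x\in\mathcal S$ and $I\in\mathcal I$, and let $a_x\in\mathbb R$. If $0\le c\le\beta\le1/(C_K\alpha)$ with $\beta>0$, and $\vartheta=1+C_K\alpha\beta$, then*
$$\mathbb E_c\max_{x\in\mathcal S}\Big(a_x+\operatorname{Re}\sum_{I\in\mathcal I}\overline{\xi_I}x_I\Big)\le\mathbb E_c\max_{x\in\mathcal S}\Big(a_x+\vartheta\operatorname{Re}\sum_{I\in\mathcal I}\overline{\xi'_I}x_I\Big)+\frac{\log|\mathcal S|}\beta .$$

*Proof.* By continuity, assume $c>0$. Replace the maximum by $\phi=\beta^{-1}\log\sum_xe^{\beta(\cdots)}$, which exceeds it by at most $\beta^{-1}\log|\mathcal S|$. Regard $F=e^{c\phi}$ as a function of a single entry $s\in\mathbb K$.

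In each unit direction we have $|\phi'|\le\alpha$, $\phi''\ge0$ and $|\phi'''|\le2\alpha\beta\phi''$. Hence $|F'''|\le\delta F''$ with $\delta=5\alpha\beta$. If $Q\ge0$ is the quadratic Taylor term of $F$ at $0$, it follows that
$$e^{-\delta|s|}Q(s)\le F(s)-F(0)-\nabla F(0)\cdot s\le e^{\delta|s|}Q(s).$$
The number $\bar Q=\mathbb EQ(\xi)$ is the same for all standardized $\xi$, and $Q(s)\le2\bar Q|s|^2$. So for small $\delta$ and $1\le\vartheta\le2$,
$$\mathbb EF(\xi_I)\le F(0)+(1+C_K'\delta)\bar Q,\qquad \mathbb EF(\vartheta\xi_I')\ge F(0)+\vartheta^2(1-C_K'\delta)\bar Q .$$
If $C_K$ is large enough, these give $\mathbb EF(\xi_I)\le\mathbb EF(\vartheta\xi_I')$. Now replace the entries one at a time. ∎

Two further observations will be used in this section and the next.

*Nets.* For fixed $A\ge1$, every $\mathcal S\subset\mathcal M$ has a subset $\mathcal S'$ of size at most $\Lambda^{CAN}$ with the following property. Each $x\in\mathcal S$ has some $x'\in\mathcal S'$ such that $|\langle T,x-x'\rangle|\le\Lambda^{-A}\|T\|$ for all $T$. To see this, approximate each factor within $\Lambda^{-A}/p$.

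*The Gaussian maximizer.* By invariance, the maximizer $u\in\mathcal M$ for $G$ is distributed as a product of independent uniform unit vectors $u_i$. Since $\mathbb E\|u_i\|_4^4\le3/4$,
$$\mathbb P(\|u\|_\infty>\alpha)\le\alpha^{-4}(3/4)^p.\tag{4.1}$$

*Proof of Theorem 4.1.* Set
$$\Gamma=\Delta+\Lambda^{3/4}\log\Lambda,\qquad\alpha=\Lambda^{-3/2},\qquad\beta=\Lambda^{5/4},\qquad \mathcal S_0=\{x\in\mathcal M:\|x\|_\infty\le\alpha\}.$$
We use nets with $A=2$. Then $(\vartheta-1)\Lambda$ and $\beta^{-1}\log|\mathcal S'|$ are both at most $C_K\Gamma$.

*I. Covering the localized tensors.* A *pattern* consists of nonempty sets $S_i\subset[d_i]$ and unit vectors $a_i$ supported on $S_i$. Its *class* is the set of products of unit vectors $r_ia_i+y_i$, where $r_i\in\mathbb K$, the vector $y_i$ vanishes on $S_i$, and $\|y_i\|_\infty\le\sqrt\alpha$.

Let $x\in\mathcal M\setminus\mathcal S_0$. Then
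$$\sum_i(1-\|x_i\|_\infty^2)\le-2\log\|x\|_\infty\le3\log\Lambda .$$
Let $S_i$ consist of one largest coordinate of $x_i$, together with all coordinates of modulus above $\sqrt\alpha$. Then $\sum_i(|S_i|-1)\le k:=3\Lambda^{3/2}\log\Lambda$.

If $|S_i|=1$, take $a_i$ to be the corresponding basis vector. Otherwise choose $a_i$ from a fixed net, within $\Lambda^{-4}$ of the direction of $x_i|_{S_i}$. The latter modes involve at most $2k$ coordinates in total. So at most $D\Lambda^{Ck}\le e^{C\Gamma^2}$ patterns occur, and
$$(1-2\Lambda^{-2})\|T\|\le\max_{\mathcal S}\max_{x\in\mathcal S'}\operatorname{Re}\langle T,x\rangle,\tag{4.2}$$
where $\mathcal S$ ranges over $\mathcal S_0$ and the classes of these patterns.

*II. Upper bound.* We claim that for each such nonempty $\mathcal S$,
$$\mathbb E_\Gamma\max_{x\in\mathcal S'}\operatorname{Re}\langle T,x\rangle\le\Lambda+C_K\Gamma.\tag{4.3}$$
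For $\mathcal S_0$ this follows from Lemma 4.3, Theorem 3.1 and Gaussian concentration.

For a class, let $\mathcal I$ be the set of indices $I$ with $I_i\notin S_i$ for at least two values of $i$. Then $|x_I|\le\alpha$ on $\mathcal I$. Apply Lemma 4.3 conditionally on the other entries. At a cost of $C_K\Gamma$, it replaces the restriction $T_{\mathcal I}$ by $\vartheta G_{\mathcal I}$, with $G$ independent of $T$. The resulting function is the real part of
$$h_0\prod_jr_j+\sum_i\langle h_i,y_i\rangle\prod_{j\ne i}r_j+\vartheta\langle G_{\mathcal I},x\rangle .$$
The scalar $h_0$ and the coordinates of $h_i\in\mathbb K^{[d_i]\setminus S_i}$ are contractions of disjoint blocks of $T$ with unit tensors. They are therefore independent, standardized and $CK$-sub-Gaussian. Let $g_0,g_i$ be the same contractions of $G$; they are independent of $G_{\mathcal I}$.

Now drop the constraints on $\|y_i\|_\infty$. The enlarged class and the law of $G_{\mathcal I}$ are invariant under linear isometries of each $\mathbb K^{[d_i]\setminus S_i}$. So we may replace $h_i$ by $|h_i|g_i/|g_i|$ without changing the law of the supremum. Since
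$$\prod_j|r_j|^2+\sum_i|y_i|^2\prod_{j\ne i}|r_j|^2\le1,$$
that supremum is then at most
$$\|G\|+(\vartheta-1)\|G_{\mathcal I}\|+V,\qquad V^2=|h_0-g_0|^2+\sum_i(|h_i|-|g_i|)^2 .$$

The first two terms form a $2$-Lipschitz function of $G$, with mean at most $\vartheta\mathbb E\|G\|$. For $V$ we use [Ver18, Theorem 3.1.1]: if $h$ has $n$ independent $K$-sub-Gaussian coordinates of unit second moment, then $|h|-\sqrt n$ is $CK^2$-sub-Gaussian. The $p+1$ terms of $V^2$ are independent, so $\mathbb Ee^{V^2/C_K}\le2^{p+1}$. This gives $\mathbb E_{2\Gamma}V\le C_K(\Gamma+p/\Gamma)\le C_K\Gamma$. Cauchy–Schwarz and Gaussian concentration now prove (4.3).

Summing exponential moments over the $e^{C\Gamma^2}$ sets in (4.2), we get
$$\mathbb E_\Gamma\big[(1-2\Lambda^{-2})\|T\|\big]\le\Lambda+C_K\Gamma.$$
Hence $\mathbb E(\|T\|-\Lambda)_+\le C_K\Gamma$.

*III. Lower bound.* It remains to show that $\mathbb E\|T\|\ge\Lambda-C_K\Gamma$. Suppose first that
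$$\mathbb P(\|u\|_\infty>\alpha)\le\Lambda^{-2}.\tag{4.4}$$
Apply Lemma 4.3 with $c=0$, this time replacing $G$ by $T$. We obtain
$$\mathbb E\|G\|\le\mathbb E\max_{x\in\mathcal S_0'\cup\{0\}}\operatorname{Re}\langle G,x\rangle+C\le\vartheta\,\mathbb E\|T\|+C\Gamma,$$
which suffices by Theorem 3.1.

By (4.1), condition (4.4) holds if $p\ge30\log\Lambda$. Suppose that $p<30\log\Lambda$, and order the dimensions so that $d_1\ge d_2\ge\cdots$. By (2.1), $d_1\ge\Lambda^2/p^2$.

If $d_2\ge\Lambda^{7/5}$, then outside probability $\Lambda^{-2}$,
$$\|u\|_\infty\le\|u_1\|_\infty\|u_2\|_\infty\le C(d_1d_2)^{-1/2}\log\Lambda\le\alpha,$$
so (4.4) holds again. If $d_2<\Lambda^{7/5}$, then (2.1) gives $\Lambda\le\sqrt{d_1}+p\Lambda^{7/10}$. A single fiber then yields $\mathbb E\|T\|\ge\sqrt{d_1}-C_K\ge\Lambda-C_K\Gamma$. ∎

## 5. Application: Fixed local dimension

Fix $d_1=\dots=d_p=d$, and let the entries of $T$ be i.i.d. copies of a fixed standardized variable $\xi$. Define
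$$\kappa=\limsup_{t\to\infty}\frac{t^2}{2\log t\,\log\big(1/\mathbb P(|\xi|>t)\big)}\in[0,\infty],$$
where the ratio is $0$ if the probability vanishes. Every sub-Gaussian law has $\kappa=0$. In this section constants may depend on $d$, on the law of $\xi$, and on other fixed parameters.

**Theorem 5.1.** *For both fields and every standardized $\xi$,*
$$\liminf_{p\to\infty}\frac{\mathbb E\|T\|}{\sqrt{p\log p}}\ge\sqrt{d-1},\qquad\limsup_{p\to\infty}\frac{\mathbb E\|T\|}{\sqrt{p\log p}}=\sqrt{\max(d-1,\ \kappa\log d)}.$$
*If $\kappa\log d<d-1$, then $\mathbb E\|T\|-\mathbb E\|G\|=O(p^{-A})$ for every $A>0$, and*
$$\mathbb E\|T\|=\sqrt{(d-1)p\log p}\,\Big(1+\Big(\frac12+o(1)\Big)\frac{\log\log p}{\log p}\Big).\tag{5.1}$$

The proof rests on a sharp bound for localized product tensors.

**Lemma 5.2.** *Let $\kappa<\kappa'<\infty$ and $A>0$. Put $\mathcal M_A=\{x\in\mathcal M:\|x\|_\infty>p^{-A}\}$ and $w=\sqrt{\kappa'p\log p\log d}$. There is $\gamma>0$ such that, for large $p$,*
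$$\mathbb E\Big(\sup_{x\in\mathcal M_A}|\langle T,x\rangle|-w\Big)_+\le e^{-\gamma p}.$$

*Proof.* *Truncation.* Fix $\kappa<\kappa_1<\kappa_2<\kappa'$. For large $t$,
$$\mathbb P(|\xi|>t)\le e^{-t^2/(2\kappa_1\log t)}.$$
Set to zero the entries of modulus above $B=\sqrt p\log p$, and recenter. The expected norm of the change is at most $2d^p\,\mathbb E|\xi|\mathbf 1_{|\xi|>B}\le e^{-p}$. We therefore work with the truncated entries.

Integrating the tail bound, and using $2\log B\sim\log p$, we get for large $p$
$$\mathbb Ee^{|T_I|^2/(\kappa_2\log p)}\le2,\qquad\log\mathbb Ee^{\operatorname{Re}(sT_I)}\le C|s|^2\log(2+|s|)\quad(s\in\mathbb C).\tag{5.2}$$
The second bound and a net of size $e^{Cp\log p}$ give $\log\mathbb Ee^{\sqrt p\,\|T\|_{\mathbb C}/2}\le Cp\log p$. Thus $\|T\|_{\mathbb C}\le C\sqrt p\log p$ outside probability $e^{-p}$, and $\mathbb E\|T\|^2\le p^2$. By Cauchy–Schwarz, it suffices to show that the supremum exceeds $w$ with exponentially small probability.

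*A small net.* Let $x\in\mathcal M_A$, and let $I$ index a largest coordinate of $x$. After adjusting the phases of the factors,
$$\sum_i|x_i-e_{I_i}|^2=2\sum_i(1-\|x_i\|_\infty)\le2A\log p .$$
Put $\delta=1/\log p$. The volume bound in $\mathbb K^{dp}$ gives a set $\mathcal N\subset\mathcal M$ with $\log|\mathcal N|\le Cp\log\log p$, such that each such $x$ has some $x'\in\mathcal N$ with $\sum_i|x_i-x_i'|^2\le\delta^2$.

Write $x_i=\langle x_i',x_i\rangle(x_i'+z_i)$, where $z_i\perp x_i'$ and $|z_i|\le2|x_i-x_i'|$. The polynomial $\zeta\mapsto\langle T,\bigotimes_i(x_i'+\zeta z_i)\rangle$ is bounded by $e^2\|T\|_{\mathbb C}$ on $|\zeta|\le1/\delta$. By Cauchy's estimate, outside probability $e^{-p}$,
$$|\langle T,x\rangle|\le|\langle T,x'\rangle|+C\delta\|T\|_{\mathbb C}\le|\langle T,x'\rangle|+C\sqrt p .$$

*Small coordinates.* Split the coordinates of each $x'\in\mathcal N$ at the threshold $\theta=p^{-1/2}\log^2p$. For those of modulus at most $\theta$, apply the second bound in (5.2) with $|s|=\sqrt p\,|x'_I|\le\log^2p$. A union bound shows that their total contribution is at most $C\sqrt p\log\log p$, for all $x'\in\mathcal N$, outside probability $e^{-p}$.

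*Large coordinates.* The remaining indices form a set $\mathcal J$ of size at most $p/\log^4p$. In each factor, all coordinates except a largest one have modulus at most $2^{-1/2}$. So $\mathcal J$ lies in a Hamming ball of radius $\log_2p$, and there are at most $d^pe^{o(p)}$ possible sets $\mathcal J$. By the first bound in (5.2),
$$\mathbb P\Big(\sum_{I\in\mathcal J}|T_I|^2>\big(w-C\sqrt p\log\log p\big)^2\Big)\le2^{|\mathcal J|}\,d^{-(\kappa'/\kappa_2-o(1))p}.$$
Since $\kappa'>\kappa_2$, a union bound over $\mathcal J$ and Cauchy–Schwarz complete the proof. ∎

*Proof of Theorem 5.1.*

*I. Lower bounds.* Fix $\delta>0$. Let $\xi'$ be the conditional expectation of $\xi$ given a finite $\sigma$-algebra, chosen so that
$$0\le\operatorname{Cov}\xi-\operatorname{Cov}\xi'\le\delta^2\operatorname{Cov}\xi$$
as real covariance matrices. Adding to $\xi'$ an independent centered Gaussian with the missing covariance gives a standardized sub-Gaussian variable. Theorem 4.1 and Jensen's inequality then give
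$$\mathbb E\|T\|\ge(1-o(1))\Lambda-\delta\,\mathbb E\|G\|.$$
As $\Lambda^2\sim(d-1)p\log p$, this proves the bound on the lower limit.

Next let $0<\kappa'<\kappa_1<\kappa$. Along some sequence $t\to\infty$ we have $\mathbb P(|\xi|>t)\ge e^{-t^2/(2\kappa_1\log t)}$. Take $p=\lceil t^2/(2\kappa'\log t\log d)\rceil$. Then $d^p\,\mathbb P(|\xi|>t)\to\infty$, so with probability tending to one,
$$\|T\|\ge\max_I|T_I|>t\sim\sqrt{\kappa'p\log p\log d}.$$
Thus the upper limit is at least $\sqrt{\kappa\log d}$, also when $\kappa=\infty$.

*II. Comparison with $G$.* Let $\kappa<\kappa'<\infty$, so that $\xi$ has exponential moments. Take $w$ as in Lemma 5.2. Fix $A>2$, put $\alpha=p^{-2A}$ and $\beta=p^A$, and let $\mathcal S_0'$ be a net of $\mathcal M\setminus\mathcal M_{2A}$ of precision $\Lambda^{-2A}\le p^{-A}$. By Lemma 5.2,
$$(1-p^{-A})\,\mathbb E\|T\|\le\mathbb E\max\Big(w,\max_{x\in\mathcal S_0'}\operatorname{Re}\langle T,x\rangle\Big)+e^{-\gamma p}.$$
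Apply Lemma 4.3 with $c=0$, including the zero tensor with offset $a_0=w$. This gives
$$\mathbb E\|T\|\le\mathbb E\max(w,\|G\|)+O(p^{2-A}).\tag{5.3}$$
In the other direction, (4.1) and Lemma 4.3 give $\mathbb E\|G\|\le\mathbb E\|T\|+O(p^{2-A})$, as in part III of the proof of Theorem 4.1.

Using Theorem 3.1 in (5.3), and letting $\kappa'\downarrow\kappa$, proves the formula for the upper limit. If $\kappa\log d<d-1$, choose $\kappa'$ with $\kappa'\log d<d-1$. Gaussian concentration then gives $\mathbb E\max(w,\|G\|)=\mathbb E\|G\|+O(e^{-p})$. Since $A$ is arbitrary, the comparison to all polynomial orders follows.

*III. The second-order term.* It remains to prove (5.1) for $G$. The inequality "$\le$" in (5.1) is the Gaussian case of [DM26, Theorem 3.1]. For "$\ge$" we use a second moment.

Put $N=\nu(d-1)p$ and $a^2=N(\log(p\log p)-C_3)$. Let $Z$ be the normalized volume of $\{x\in\mathcal M:\sqrt\nu\operatorname{Re}\langle G,x\rangle\ge a\}$. Let $\rho=|\langle u,u'\rangle|$ for independent uniform $u,u'\in\mathcal M$. Two standard normal variables with correlation at most $\rho$ both exceed $a$ with probability at most $e^{-a^2/(1+\rho)}$. Hence
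$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\le Ca^2\,\mathbb Ee^{a^2\rho/(1+\rho)}.$$

Beta integrals give $\mathbb E\rho^k\le(C/k)^{N/2}$ for $k\ge1$. For $0<s\le\log p$, Markov's inequality with $k=N/s$ gives $\mathbb P(\rho\ge e^{-s})\le(Cs/p)^{N/2}$. Since $1/(1+e^s)\le\frac12-\frac15\min(s,1)$,
$$e^{a^2/(1+e^s)}\,\mathbb P(\rho\ge e^{-s})\le\Big(Ce^{-C_3}\,s\log p\cdot p^{-2\min(s,1)/5}\Big)^{N/2}\le1$$
for a large constant $C_3$ and all large $p$.

Integration gives $\mathbb Ee^{a^2\rho/(1+\rho)}\le e^{a^2/p}+a^2\le p^C$. Therefore $\mathbb P(Z>0)\ge p^{-C}$. By Gaussian concentration, $\sqrt\nu\,\mathbb E\|G\|\ge a-C\sqrt{\log p}$, which proves (5.1). ∎

## Appendix A. Comparison with prior bounds

Fix $p\ge3$, and let $d_i=\lfloor\eta_id_1\rfloor\to\infty$ with $\eta_1=1$. Put $S(t)=\sum_i\eta_i\log(1+t_i)$ and $\bar\eta=(\eta_1\cdots\eta_p)^{1/p}$. By Theorem 4.1, the square of the expected norm in Model $A_{\mathbb K}$ converges to
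$$\bar\eta^{-1}\inf_t\Big(1+\sum_i\frac1{t_i}\Big)S(t).\tag{A.1}$$

For either field, the square of the bound in [DM26, Theorem 3.1] is the minimum over $\alpha>0$ of
$$\psi_p^{\mathbb C}(\alpha;\eta_2,\dots,\eta_p)^2=\bar\eta^{-1}\prod_i\Big(1+\frac1{t_i}\Big)\cdot\frac{e^{\alpha S(t)-1}}\alpha,\qquad t_i=\frac1{\alpha\eta_i}.$$
We have $e^{\alpha S-1}/\alpha\ge S$ and $\prod_i(1+1/t_i)>1+\sum_i1/t_i$. So this minimum is strictly larger than (A.1) for every choice of aspect ratios. For $p=3$ and equal dimensions, the moment bound is about $3.04$, and the limit is about $2.87$.
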